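\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{definition}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}

\title[Seshadri constants of generic abelian varieties]{Seshadri constants of generic abelian varieties, contact curves and mass concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

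\begin{abstract}
We prove that the Seshadri constant $\epsilon(L)$ of a very general polarized abelian variety $(X,L)$ of dimension $n$, of any polarization type, is at least $\left(1-\frac2n-O(n^{-3/2})\right)(L^n)^{1/n}$. Thus the volume bound $(L^n)^{1/n}$ is asymptotically attained, and the factor $4$ between it and the lower bound of Lazarsfeld and Bauer is removed. In every dimension $L^n/32\leq\epsilon(L)^n\leq L^n$, and for principal polarizations the Seshadri constant is determined up to a bounded additive error. The result parallels the principle, used by Luef and Wang for Gabor frames, that mass concentration is unobstructed on a transcendental torus. We use functional transcendence of the periods, in the form of Gao's Ax--Schanuel theorem. The main step is a positivity theorem for normal bundles of curves. It also gives a bound, linear in the genus, for the number of torsion points on a curve.
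\end{abstract}

\maketitle

\section{Introduction}

Let $X=\C^n/\Gamma$ be an abelian variety of dimension $n\geq2$ and let $L$ be an ample line bundle on $X$. The Seshadri constant of $L$, introduced by Demailly \cite{Dem92}, is
$$
\epsilon(L):=\inf_{C\ni0}\frac{L\cdot C}{\mult_0C},
$$
where $C$ runs over the irreducible curves through the origin. By translation, any other base point gives the same number. One always has the volume bound $\epsilon(L)\leq(L^n)^{1/n}$. In the other direction, Lazarsfeld \cite{La96} proved that $\epsilon(L)\geq\frac\pi4m(\Gamma)$, where $m(\Gamma)$ is the Buser--Sarnak invariant, the squared length of a shortest period in the flat metric defined by $L$. Together with an averaging argument over lattices, due to Buser--Sarnak \cite{BS} for principal polarizations and to Bauer \cite{Ba98} in general, this gives
\begin{equation}\label{eq:LB}
\frac{2^{1/n}}{4}\,(L^n)^{1/n}\leq\epsilon(L)\leq(L^n)^{1/n}
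\end{equation}
for a very general $(X,L)$ of any given type. Exact values are known for very general abelian surfaces \cite{St,Ba99} and for principally polarized threefolds \cite{BSz}; see \cite{Deb,Al} for further results on small Seshadri constants. In high dimension, to our knowledge, the constant $1/4$ in \eqref{eq:LB} has not been improved. The denser lattices of \cite{Au} only affect the factor $2^{1/n}$. In fact no choice of lattice can close the gap, since Blichfeldt's bound for sphere packings \cite{Bl} says that
\begin{equation}\label{eq:Bl}
\left(\tfrac\pi4m(\Gamma)\right)^n\leq(n+1)\,2^{-n}\,L^n .
\end{equation}
The recent work on maximal Seshadri constants \cite{OAI,NOB} concerns constants at many very general points. The following one-point problem has remained open.

\medskip
\noindent
\textbf{Problem A}: What is the asymptotic size, as $n\to\infty$, of the Seshadri constant of a very general polarized abelian variety? Can the factor $1/4$ in \eqref{eq:LB} be replaced by $1-o(1)$?

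\medskip

Let $c_n$ be the largest integer $c\geq0$ with $c(c+1)/2\leq n-2$, and put
\begin{equation}\label{eq:theta}
\rho_n:=n-1-c_n\geq1,\qquad \theta_n:=\frac{\rho_n}{\rho_n+2}=1-\frac{2}{n+1-c_n}.
\end{equation}
Since $c_n<\sqrt{2n}$, we have $\theta_n=1-\frac2n-O(n^{-3/2})$. Our first result solves Problem A.

\begin{theorem}[First main theorem]\label{th:main1}
Let $X$ be a generic abelian variety of dimension $n\geq2$ (see the definition below) and let $L$ be an ample line bundle on $X$. Then
$$
\theta_n\,(L^n)^{1/n}\leq\epsilon(L)\leq(L^n)^{1/n}.
$$
In particular $\epsilon(L)^n\geq L^n/32$. If $L$ is a principal polarization then, as $n\to\infty$,
$$
0\leq(n!)^{1/n}-\epsilon(L)\leq\frac2e+o(1),\qquad\text{so that}\qquad \epsilon(L)=\frac ne+\frac{\log n}{2e}+O(1).
$$
\end{theorem}

\begin{definition}\label{de:generic}
We call a complex abelian variety of dimension $n$ generic if it cannot be defined over a subfield of $\C$ whose transcendence degree over $\Q$ is less than $n(n+1)/2$.
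\end{definition}

\noindent
\textbf{Remark.} \emph{A very general polarized abelian variety of any type is generic (see section \ref{ss:AS}). Since $\theta_n\geq1/3$, Theorem \ref{th:main1} improves \eqref{eq:LB} for every $n\geq3$. We do not determine the exact value of $\epsilon(L)$. For generic principally polarized varieties of dimension $2$ and $3$ it is $4/3$ and $12/7$ respectively \cite{St,BSz}, which is strictly below the volume bound. We do not know whether the volume bound is attained exactly when $n$ is large.}

\medskip

Our second result translates Theorem \ref{th:main1} into interpolation and K\"ahler geometry.

\begin{theorem}[Second main theorem]\label{th:main2}
Let $X$ and $L$ be as in Theorem \ref{th:main1}.
\begin{itemize}
\item[(1)] If $s\geq0$ is an integer with $\theta_n(L^n)^{1/n}>n+s$, then $L$ separates $s$-jets at every point. Conversely, separation of $s$-jets at one point forces $(L^n)^{1/n}\geq s+1$.
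\item[(2)] For every $0<v<\theta_n^n$ there is a K\"ahler form in $c_1(L)$ for which $X$ contains a holomorphically and isometrically embedded Euclidean ball occupying the fraction $v$ of its volume.
\end{itemize}
\end{theorem}

\noindent
\textbf{Remark.} \emph{We have $\theta_n^n\geq1/32$ and $\theta_n^n\to e^{-2}$. For the flat metric the corresponding fraction is exponentially small by \eqref{eq:Bl}.}

\medskip

The proof also bounds the number of torsion points on a curve.

\begin{theorem}[Third main theorem]\label{th:main3}
Let $X$ be a generic abelian variety of dimension $n\geq2$, and let $\nu:C\to X$ be a non-constant map from a smooth projective curve of genus $g$. Then at most
$$
\frac{2g-2}{(n-1)\,\theta_n}
$$
points of $C$ are mapped to torsion points. For $n=g=2$ this bound is attained.
\end{theorem}

The three main theorems are deduced from Theorems A and B, which are stated in sections \ref{ss:I} and \ref{ss:II}. Here is the plan of the paper.

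\tableofcontents

\subsection{Background}

Luef and Wang \cite{LW} call a lattice $\Gamma\subset\C^n$ transcendental if $\C^n/\Gamma$ has no proper subvariety of positive dimension. Their frame criterion rests on the following mechanism. Demailly's mass concentration \cite{Dem93} turns the volume of the torus into a logarithmic pole at the origin. On a transcendental torus there is no subvariety along which this pole could spread, so the Seshadri constant equals the volume bound (this uses \cite{DP,To}). H\"ormander's estimate then converts the isolated pole into interpolation.

An abelian variety of dimension $n\geq2$ is never transcendental in this sense. Our argument resembles this mechanism in its first step. Mass is concentrated at the origin by a dimension count, and the pole may now spread along a curve. If $X$ is generic, this curve deforms over the whole moduli space. The Ax--Schanuel theorem forces the deformation to be highly non-degenerate. This makes the normal bundle of the curve so positive that the spreading costs at most the factor $\theta_n$.

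Several ingredients have a history. Deforming a curve which obstructs a Seshadri bound, and differentiating sections along it, are ideas of Ein--Lazarsfeld \cite{EL} and Ein--K\"uchle--Lazarsfeld \cite{EKL}; see Nakamaye \cite{Na} for abelian varieties. In those papers the point moves, whereas here the variety moves. Infinitesimal methods for curves on generic abelian varieties were developed by Pirola \cite{Pi}. Ax--Schanuel theorems were used to prove non-degeneracy of Betti maps by Andr\'e--Corvaja--Zannier \cite{ACZ}, and the version we need is due to Gao \cite{Gao20}. The computation in section \ref{ss:rank} is modelled on the classical proof that the fibres of a Gauss map are linear \cite{GH}.

\subsection{Part I: Contact curves}\label{ss:I}

Write $V:=T_0X$, so that $T_X=V\otimes\cO_X$. Unless stated otherwise, curves are smooth, connected and projective. For a non-constant map $\nu:C\to X$, let $D_\nu$ be the scheme-theoretic fibre $\nu^{-1}(0)$. It is an effective divisor, and we put
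$$
m(\nu):=\deg D_\nu .
$$
If $\nu$ is the normalization of a curve in $X$, then $m(\nu)$ is the multiplicity of that curve at the origin.

\begin{definition}\label{de:contact}
A contact curve in $X$ is a triple $(C,\nu,M)$, where $\nu:C\to X$ is non-constant and $M$ is a line bundle quotient of $V\otimes\cO_C$ such that the composition
$$
T_C\xrightarrow{\ d\nu\ }V\otimes\cO_C\longrightarrow M
$$
is zero.
\end{definition}

In other words, a contact curve is a curve together with a family of hyperplanes tangent to it, and $\deg M$ is the degree of this family.

\medskip
\noindent
\textbf{Theorem A.} \emph{Let $X$ be a generic abelian variety of dimension $n\geq2$. Then every contact curve $(C,\nu,M)$ in $X$ satisfies}
$$\deg M\geq\theta_n\,m(\nu).
$$

\subsection{Part II: Mass concentration}\label{ss:II}

The largest pole that can be created at the origin, with no control on where else it appears, is measured by
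$$
\mu(L):=\sup\left\{\frac{\ord_0f}{k}:\ k\geq1,\ 0\neq f\in H^0(X,L^{\otimes k})\right\}.
$$
The Seshadri constant measures the largest isolated pole. On a generic abelian variety the two are almost equal.

\medskip
\noindent
\textbf{Theorem B.} \emph{Let $X$ be a generic abelian variety of dimension $n\geq2$ and let $L$ be ample. Then}
$$
\theta_n\,\mu(L)\leq\epsilon(L)\leq(L^n)^{1/n}\leq\mu(L).
$$

\noindent
\textbf{Remark.} \emph{In particular, every effective divisor in $|kL|$ has multiplicity at most $\theta_n^{-1}k\,(L^n)^{1/n}$ at the origin. This is an inequality of Nagata type, sharp up to the factor $\theta_n$.}

\section{Preliminaries}

\subsection{Seshadri constants}

We use the following known facts for an ample line bundle $L$ on an abelian variety $X$.
\begin{itemize}
\item[(S1)] $\epsilon(L)\leq(L^n)^{1/n}$. If $\sigma$ is the blow-up of the origin with exceptional divisor $E$, and $\gamma>0$ is rational, then $\sigma^*L-\gamma E$ is ample if and only if $\gamma<\epsilon(L)$ \cite[\S5.1]{Laz}.
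\item[(S2)] If $\epsilon(L)>n+s$, then $L=K_X\otimes L$ separates $s$-jets at every point. This is Demailly's consequence of H\"ormander's estimate \cite[\S6]{Dem92}, \cite[\S5.1]{Laz}.
\item[(S3)] $\epsilon(L)$ is the supremum of the numbers $\pi r^2$ for which the Euclidean ball of radius $r$ in $\C^n$ embeds holomorphically and isometrically into $(X,\omega)$ for some K\"ahler form $\omega\in c_1(L)$. See \cite{MP} and \cite[\S3.4]{LW}.
\end{itemize}
In the algebraic setting, mass concentration is a dimension count.

\begin{lemma}\label{le:mass}
$\mu(L)\geq(L^n)^{1/n}$.
\end{lemma}

\begin{proof}
Fix $0<\gamma<(L^n)^{1/n}$. Vanishing to order at least $t=\lceil\gamma k\rceil$ at the origin imposes at most $\binom{n+t-1}{n}=(\gamma k)^n/n!+O(k^{n-1})$ linear conditions. For large $k$ this is less than $h^0(L^{\otimes k})=k^nL^n/n!$.
\end{proof}

\subsection{The universal family and the Ax--Schanuel theorem}\label{ss:AS}

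Suppose that $X$ is defined over an algebraically closed subfield of $\C$. Then so are its finite subgroups, its polarizations and its level structures. This has two consequences. First, genericity is invariant under isogeny. Second, a polarized abelian variety is generic exactly when its moduli point lies in no proper closed subvariety defined over $\overline\Q$. There are only countably many such subvarieties, so a very general member of each moduli space is generic.

Let $\Sym_n$ be the space of complex symmetric $n\times n$ matrices and $\mathfrak H\subset\Sym_n$ the Siegel upper half-space. Let $\mathcal M$ be the connected fine moduli space of principally polarized abelian varieties of dimension $n$ with symplectic level $4$ structure, and let $\mathcal X\to\mathcal M$ be the universal family. Both are defined over $\overline\Q$. We write
$$
u:\C^n\times\mathfrak H\longrightarrow\mathcal X
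$$
for the uniformization. It is a covering map, and on $\C^n\times\{\Omega\}$ it is the quotient by $\Z^n+\Omega\Z^n$.

The following is the weak form of Gao's Ax--Schanuel theorem \cite[Theorems 1.1 and 3.5]{Gao20}.

\begin{theorem}[Gao]\label{th:gao}
Let $Z\subset\C^n\times\mathfrak H$ be an irreducible closed analytic subset. Let $Z^{\rm Zar}$ be its Zariski closure in $\C^n\times\Sym_n$, let $u(Z)^{\rm Zar}$ be the Zariski closure of $u(Z)$ in $\mathcal X$, and let $u(Z)^{\rm ws}$ be the smallest weakly special (equivalently, bi-algebraic) subvariety of $\mathcal X$ containing $u(Z)$. Then
$$
\dim Z^{\rm Zar}+\dim u(Z)^{\rm Zar}\geq\dim Z+\dim u(Z)^{\rm ws}.
$$
\end{theorem}

We need two standard facts about weakly special subvarieties.
\begin{itemize}
\item[(W1)] A weakly special subvariety of $\mathcal M$ which lies in no proper special subvariety is a point or all of $\mathcal M$. This follows from Moonen's description \cite[\S4]{Mo}, because the adjoint group of $\mathrm{Sp}_{2n}$ is simple.
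\item[(W2)] A weakly special subvariety of $\mathcal X$ maps onto a weakly special subvariety of $\mathcal M$. Over the latter, after a finite base change, it is a translate of an abelian subscheme by a torsion section and a constant section of the isotrivial part \cite[Proposition 1.1]{Gao17}.
\end{itemize}
Let $\Sigma\subset\mathcal X$ be the union of all torsion multisections and of the preimages of all proper special subvarieties of $\mathcal M$. It is a countable union of proper closed subvarieties.

\begin{corollary}\label{co:AS}
Let $\mathcal Y\subset\mathcal X$ be an irreducible closed subvariety, let $Y\subset\C^n\times\Sym_n$ be an affine subspace, and let $Z_0$ be a connected complex submanifold contained in $Y\cap u^{-1}(\mathcal Y)$. Assume that $\Omega$ is not constant on $Z_0$ and that $u(Z_0)\not\subset\Sigma$. Then
$$
\dim Z_0\leq\dim Y-\operatorname{codim}_{\mathcal X}\mathcal Y .
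$$
\end{corollary}

\begin{proof}
Let $Z$ be an irreducible component of $Y\cap u^{-1}(\mathcal Y)$ containing $Z_0$. The image of $u(Z)^{\rm ws}$ in $\mathcal M$ is weakly special, has positive dimension, and lies in no proper special subvariety. By (W1) it is $\mathcal M$. The geometric generic fibre of $\mathcal X\to\mathcal M$ is simple and not isotrivial. So by (W2), $u(Z)^{\rm ws}$ is either a torsion multisection or $\mathcal X$. The first case is excluded because $u(Z)\not\subset\Sigma$. Theorem \ref{th:gao} now gives $\dim Y+\dim\mathcal Y\geq\dim Z+\dim\mathcal X$.
\end{proof}

\subsection{Vector bundles on curves}

\begin{lemma}\label{le:nef}
Let $N$ be a vector bundle on a curve $C$ and let $a\in\Q$. Assume that for every finite map of curves $\varphi:C'\to C$, every line bundle quotient of $\varphi^*N$ has degree at least $a\deg\varphi$. Then:
\begin{itemize}
\item[(1)] $\deg N\geq a\operatorname{rank}N$;
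\item[(2)] if $j\geq0$ and $P$ is a line bundle with a non-zero map $S^jN\to P$, then $\deg P\geq ja$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\varphi:C'\to C$ with $a\deg\varphi\in\Z$, and a line bundle $H$ of this degree on $C'$. By the Barton--Kleiman criterion \cite[Proposition 6.1.18]{Laz}, the bundle $\varphi^*N\otimes H^{-1}$ is nef. Hence its determinant and its symmetric powers are nef \cite[Theorem 6.2.12]{Laz}. The determinant gives (1). For (2), the image of $S^j(\varphi^*N\otimes H^{-1})$ in $\varphi^*P\otimes H^{-j}$ is a line bundle quotient of a nef bundle, so it has non-negative degree.
\end{proof}

\section{Deformations of contact curves and proof of Theorem A}

Throughout this section $X$ is generic and $(C,\nu,M)$ is a contact curve in $X$.

\subsection{Spreading out}\label{ss:spread}

Choose an isogeny $\iota$ from $X$ onto a principally polarized abelian variety. The target is again generic. The triple $(C,\iota\circ\nu,M)$ is a contact curve, and $m(\iota\circ\nu)\geq m(\nu)$. So we may assume that $X$ is a fibre of $\mathcal X\to\mathcal M$.

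Write $D_\nu=\sum e_ip_i$ with distinct points $p_i$. The moduli point of $X$, the curve $C$, the map $\nu$, the quotient $M$ and the points $p_i$ are all defined over a finitely generated $\overline\Q$-subalgebra of $\C$. Its spectrum dominates $\mathcal M$, because $X$ is generic. Shrink this spectrum, and pass to a locally closed subvariety which is \'etale over $\mathcal M$. Over $\C$ we obtain the following data.
\begin{itemize}
\item[(F1)] A smooth irreducible variety $B$ with an \'etale map $B\to\mathcal M$, and a smooth projective family of connected curves $\mathcal C\to B$.
\item[(F2)] A morphism $\mathcal C\to\mathcal X$ over $\mathcal M$, again denoted by $\nu$, which is non-constant on every fibre.
\item[(F3)] A line bundle quotient of $\nu^*T_{\mathcal X/\mathcal M}$, again denoted by $M$, which kills $d\nu(T_{\mathcal C/B})$. Its degree on the fibres is the original $\deg M$.
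\item[(F4)] Disjoint sections $P_i$ of $\mathcal C\to B$ such that the ideal of the zero section of $\mathcal X$ pulls back to $\cO_{\mathcal C}(-\mathcal D)$, where $\mathcal D:=\sum e_iP_i$.
\end{itemize}
It suffices to prove the inequality of Theorem A on one fibre of this family.

\subsection{The quadratic form of the family}\label{ss:form}

Choose a small ball $B_0\subset B$, identify it with an open subset of $\mathfrak H$, and let $\mathcal C_0$ be the part of $\mathcal C$ lying over $B_0$. Over $B_0$ the uniformization trivializes the relative tangent bundle of $\mathcal X$. Thus we have an exact sequence
\begin{equation}\label{eq:K}
0\longrightarrow K\longrightarrow\C^n\otimes\cO_{\mathcal C_0}\longrightarrow M\longrightarrow0,
\end{equation}
where $K$ has rank $n-1$.

Locally on $\mathcal C_0$, lift $\nu$ to a map $(z,\Omega)$ into $\C^n\times\mathfrak H$. Choose a local frame of $M$. The map onto $M$ becomes $v\mapsto\xi^Tv$, for a nowhere vanishing holomorphic column vector $\xi$. By (F3), the $1$-form $\xi^Tdz$ vanishes on the fibres of $\mathcal C_0\to B_0$. Since the entries of $\Omega$ are coordinates on $B_0$, there is a unique holomorphic symmetric matrix $Q$ such that
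\begin{equation}\label{eq:Q}
\xi^Tdz=\tr(Q\,d\Omega).
\end{equation}

\begin{lemma}\label{le:form}
The local expressions $(v,v')\mapsto v^TQv'$, for $v,v'\in K$, define a global holomorphic symmetric form
$$
q:S^2K\longrightarrow M(-\mathcal D)\quad\text{on }\mathcal C_0 .
$$
\end{lemma}

\begin{proof}
A change of frame of $M$ multiplies $\xi$ and $Q$ by the same function. Any other lift of $\nu$ has the form $z+\alpha+\Omega\beta$ with $\alpha,\beta\in\Z^n$. Passing to it adds $\xi^Td\Omega\,\beta$ to the left-hand side of \eqref{eq:Q}, and hence adds $\frac12(\xi\beta^T+\beta\xi^T)$ to $Q$. This matrix restricts to zero on $K=\ker\xi^T$. So $q$ is a well-defined form with values in $M$.

Near a point of $P_i$, choose coordinates $(y,\Omega)$ with $P_i=\{y=0\}$, and choose the lift with $z=0$ on $P_i$. By (F4), $z=y^{e_i}h(y,\Omega)$ with $h$ holomorphic. The coefficient of $dy$ in $\xi^Tdz$ vanishes, and the coefficients of the $d\Omega_{kl}$ are divisible by $y^{e_i}$. Hence $Q$ is divisible by $y^{e_i}$.
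\end{proof}

\noindent
\textbf{Remark.} \emph{Suppose that the curves lie on the theta divisor $\{\vartheta=0\}$ and that $\xi=\nabla\vartheta$. By the heat equation, $Q$ is then a constant multiple of the Hessian of $\vartheta$. So $q$ plays the role of a second fundamental form, even when no hypersurface is given.}

\subsection{The rank of the quadratic form}\label{ss:rank}

This is the only place where functional transcendence enters.

\begin{proposition}\label{pr:rank}
The generic rank $\rho$ of $q$ on $\mathcal C_0$ satisfies $\rho\geq\rho_n$.
\end{proposition}

\begin{proof}
Put $c:=n-1-\rho$ and $b:=c(c+1)/2$. We must show that $b\leq n-2$. Suppose instead that $b\geq n-1$.

\medskip
\noindent
\textbf{Step 1: Adding one variable.} Choose a small connected open set $W\subset\mathcal C_0$ with the following properties: $q$ has constant rank $\rho$ on $W$, the lift $(z,\Omega)$ is an embedding of $W$, and some entry $\xi_i$ has no zeros on $W$. This is possible by (F1) and (F2). Choose the frame of $M$ so that $\xi_i=1$. On $\widehat W:=W\times\C$, with last coordinate $w$, put
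$$
\widehat\Omega:=\begin{pmatrix}\Omega&z\\ z^T&w\end{pmatrix},\qquad
\widehat Q:=\begin{pmatrix}Q&-\xi/2\\ -\xi^T/2&0\end{pmatrix}.
$$
The map $\widehat\Omega$ embeds $\widehat W$ in $\Sym_{n+1}$ as a submanifold of codimension $n-1$. We identify tangent vectors of $\widehat W$ with their images. Orthogonal complements in $\Sym_{n+1}$ are taken for the non-degenerate bilinear form $\tr(AA')$. Equation \eqref{eq:Q} becomes
\begin{equation}\label{eq:hat}
\tr(\widehat Q\,d\widehat\Omega)=0\quad\text{on }\widehat W .
\end{equation}

The kernel of $\widehat Q$ is
$$
U=\{(v,s)\in\C^n\times\C:\ \xi^Tv=0,\ Qv=s\xi/2\}.
$$
The projection $(v,s)\mapsto v$ maps $U$ isomorphically onto the radical of $q$. So $U$ is a holomorphic vector bundle of rank $c$ on $\widehat W$. At each point put
$$
F:=\{A\in\Sym_{n+1}:\widehat QA=0\}=\operatorname{span}\{xx'^T+x'x^T:\ x,x'\in U\}.
$$
Then $\dim F=b$. Since $U\to\C^n$ is injective, an element of $F$ is determined by its upper left $n\times n$ block.

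\medskip
\noindent
\textbf{Step 2: A map with large fibres.} Consider the holomorphic map
$$
\Psi:=(\widehat Q,\ \widehat Q\,\widehat\Omega)
$$
from $\widehat W$ to pairs of matrices. We claim that at every point
\begin{equation}\label{eq:ker}
\dim\ker d\Psi\geq b-n+2 .
\end{equation}
Fix a point, and let $T\subset\Sym_{n+1}$ be the tangent space of $\widehat W$ there. Write $d_A$ for the derivative in the direction $A\in T$. The exterior derivative of \eqref{eq:hat} gives
\begin{equation}\label{eq:sym}
\tr\big((d_A\widehat Q)A'\big)=\tr\big((d_{A'}\widehat Q)A\big),\qquad A,A'\in T .
\end{equation}
Let $x,x'$ be local sections of $U$. Differentiating $x^T\widehat Qx'=0$ gives $x^T(d\widehat Q)x'=0$. Hence
\begin{equation}\label{eq:Fperp}
d_{A'}\widehat Q\in F^\perp\qquad\text{for all }A'\in T .
\end{equation}
Put $G:=T^\perp\cap F^\perp$ and $a:=\dim G$. Since $\dim T^\perp=n-1$, we have
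$$
\dim(T\cap F)=b-(n-1)+a .
$$
If $A\in T\cap F$, then the right-hand side of \eqref{eq:sym} vanishes for all $A'\in T$, by \eqref{eq:Fperp}. So $d_A\widehat Q\in T^\perp$, and therefore $d_A\widehat Q\in G$.

The matrix $\widehat Q$ itself belongs to $G$, by \eqref{eq:hat} and the definition of $F$. Its $(i,n+1)$ entry is the constant $-1/2$. So the elements of $G$ with vanishing $(i,n+1)$ entry form a hyperplane of $G$, and $d_A\widehat Q$ lies in this hyperplane. Thus the linear map $A\mapsto d_A\widehat Q$ has rank at most $a-1$ on $T\cap F$, and its kernel has dimension at least $b-n+2$. For $A$ in this kernel we have $d_A\widehat Q=0$ and
$$
d_A(\widehat Q\,\widehat\Omega)=(d_A\widehat Q)\,\widehat\Omega+\widehat QA=0 .
$$
This proves \eqref{eq:ker}.

\medskip
\noindent
\textbf{Step 3: An atypical intersection.} Let $\mathcal Y$ be the Zariski closure of $\nu(\mathcal C)$. It is irreducible of codimension $n-1$ in $\mathcal X$. It dominates $\mathcal M$ with one-dimensional general fibre, so it lies in none of the countably many subvarieties which make up $\Sigma$. By Baire's theorem we may choose a point $p\in\widehat W$ at which $d\Psi$ has maximal rank and $u(z(p),\Omega(p))\notin\Sigma$.

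By the constant rank theorem and \eqref{eq:ker}, the fibre of $\Psi$ through $p$ is, near $p$, a connected submanifold $\widehat Z$ with
$$
\dim\widehat Z\geq b-n+2\geq1 .
$$
On $\widehat Z$ we have $\widehat Q(p)\big(\widehat\Omega-\widehat\Omega(p)\big)=0$. That is, $\widehat Z$ lies in the affine space $\widehat\Omega(p)+F(p)$, which has dimension $b$. By Step 1 the block $\Omega$ is injective on this affine space.

Now forget the coordinate $w$. We obtain an affine subspace $Y\subset\C^n\times\Sym_n$ of dimension $b$, and a connected submanifold $Z_0\subset Y\cap u^{-1}(\mathcal Y)$ of dimension at least $b-n+2$. The function $\Omega$ is not constant on $Z_0$, and $u(Z_0)\not\subset\Sigma$. Corollary \ref{co:AS} gives $\dim Z_0\leq b-n+1$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}[Proof of Theorem A]
Choose a fibre $C$ of $\mathcal C_0\to B_0$ on which $q$ has generic rank $\rho$, and restrict everything to $C$. Write $D:=\mathcal D|_C$, so that $\deg D=m(\nu)$. Let $R\subset K$ be the kernel of the map $K\to K^*\otimes M(-D)$ defined by $q$. It is a saturated subsheaf, so $K':=K/R$ is a vector bundle of rank $\rho$.

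By \eqref{eq:K} we have $\deg K=-\deg M$. Also $\deg R\leq0$, because $R$ is a subsheaf of a trivial bundle. Hence
\begin{equation}\label{eq:degK}
\deg K'\geq-\deg M .
\end{equation}
The form $q$ descends to a generically non-degenerate form $S^2K'\to M(-D)$. Its discriminant is a non-zero section of
$$
(\det K')^{\otimes(-2)}\otimes M(-D)^{\otimes\rho}.
$$
This line bundle therefore has non-negative degree. With \eqref{eq:degK} we get
$$
0\leq-2\deg K'+\rho\,\big(\deg M-m(\nu)\big)\leq(\rho+2)\deg M-\rho\,m(\nu).
$$
By Proposition \ref{pr:rank}, $\rho/(\rho+2)\geq\theta_n$, and the theorem follows.
\end{proof}

\section{Normal bundles and proofs of the main theorems}

\subsection{Positivity of the normal bundle}

For a non-constant map $\nu:C\to X$, let $T_\nu\subset V\otimes\cO_C$ be the saturation of $d\nu(T_C)$, and put
$$
N_\nu:=(V\otimes\cO_C)/T_\nu .
$$
This is a vector bundle of rank $n-1$.

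\begin{proposition}\label{pr:normal}
Let $X$ be generic. Then:
\begin{itemize}
\item[(1)] $\deg N_\nu\geq(n-1)\,\theta_n\,m(\nu)$;
\item[(2)] if $j\geq0$ and $P$ is a line bundle with a non-zero map $S^jN_\nu\to P$, then $\deg P\geq j\,\theta_n\,m(\nu)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\varphi:C'\to C$ be finite and let $M$ be a line bundle quotient of $\varphi^*N_\nu$. Then $(C',\nu\circ\varphi,M)$ is a contact curve, and $m(\nu\circ\varphi)=m(\nu)\deg\varphi$. By Theorem A, Lemma \ref{le:nef} applies with $a=\theta_nm(\nu)$.
\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}[Proof of Theorem B]
By (S1) and Lemma \ref{le:mass}, only the inequality $\epsilon(L)\geq\theta_n\mu(L)$ remains. Let $0\neq f\in H^0(X,L^{\otimes k})$ and put $t:=\ord_0f$. Let $\nu:C\to X$ be the normalization of an irreducible curve through the origin. Write $d:=\deg\nu^*L$ and $m:=m(\nu)$. We must show that
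\begin{equation}\label{eq:goal}
\frac dm\geq\theta_n\,\frac tk .
\end{equation}

We differentiate $f$ along constant vector fields $v\in V$, in local trivializations of $L$. Let $j\geq0$ be the smallest order of a derivative of $f$ which does not vanish identically on $\nu(C)$. Some derivative of order $t$ is non-zero at the origin, so
$$
j\leq t .
$$
All derivatives of order less than $j$ vanish on $\nu(C)$. By the Leibniz rule, the formula
$$
v_1\cdots v_j\longmapsto(\partial_{v_1}\cdots\partial_{v_j}f)\circ\nu
$$
is therefore compatible with changes of trivialization. It defines a non-zero map $S^jV\otimes\cO_C\to\nu^*L^{\otimes k}$, which has two further properties.

First, if $j\geq1$, differentiate the identity $(\partial_{v_2}\cdots\partial_{v_j}f)\circ\nu=0$ along $C$. This shows that the map kills $T_\nu\cdot S^{j-1}V$ at a general point, and hence everywhere. So it factors through $S^jN_\nu$.

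Second, the derivatives of order $j$ of $f$ lie in the $(t-j)$-th power of the maximal ideal of the origin. This maximal ideal pulls back to $\cO_C(-D_\nu)$. So we obtain a non-zero map
$$
S^jN_\nu\longrightarrow\nu^*L^{\otimes k}\big(-(t-j)D_\nu\big).
$$
By Proposition \ref{pr:normal} (2), we have $kd-(t-j)m\geq j\theta_nm$. Since $j\leq t$ and $\theta_n<1$, it follows that
$$
\frac{kd}{m}\geq t-(1-\theta_n)j\geq\theta_nt ,
$$
which is \eqref{eq:goal}.
\end{proof}

\subsection{Proofs of the three main theorems}

\begin{proof}[Proof of Theorem \ref{th:main1}]
The first statement is contained in Theorem B. The bound $\theta_n^n\geq1/32$ is checked in section \ref{ss:num}. For a principal polarization $L^n=n!$, so by \eqref{eq:theta}
$$
0\leq(n!)^{1/n}-\epsilon(L)\leq\frac{2\,(n!)^{1/n}}{n+1-c_n}.
$$
Stirling's formula gives $(n!)^{1/n}=\frac ne+\frac{\log(2\pi n)}{2e}+o(1)$, and the remaining statements follow.
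\end{proof}

\noindent
\textbf{Remark.} \emph{Ampleness is an open condition in families. So by (S1), for every rational $0<\gamma<\theta_n(L^n)^{1/n}$, the inequality $\epsilon(L)>\gamma$ holds on a non-empty Zariski open subset of the moduli space. In particular it holds for many abelian varieties defined over number fields.}

\begin{proof}[Proof of Theorem \ref{th:main2}]
The first half of (1) follows from Theorem \ref{th:main1} and (S2). For the converse, separation of $s$-jets gives
$$
\frac{L^n}{n!}=h^0(X,L)\geq\binom{n+s}{n}\geq\frac{(s+1)^n}{n!}.
$$
For (2), a ball of radius $r$ has volume $(\pi r^2)^n/n!$, while $X$ has volume $L^n/n!$. Now apply (S3) and Theorem \ref{th:main1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main3}]
Suppose that $m$ distinct points of $C$ are mapped to torsion points, and let the integer $\ell\geq1$ kill their images. Then $\nu':=\ell\nu$ is non-constant and $m(\nu')\geq m$. Since $T_C$ injects into $T_{\nu'}$, we have $\deg N_{\nu'}=-\deg T_{\nu'}\leq2g-2$. Proposition \ref{pr:normal} (1) gives $(n-1)\theta_nm\leq2g-2$. The case of equality is treated in section \ref{ss:two}.
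\end{proof}

\section{Examples and explicit constants}

\subsection{Curves of genus two}\label{ss:two}

Let $C$ be a very general curve of genus two. Its Jacobian $X$ is generic. Embed $C$ in $X$ using a Weierstrass point as the origin. Then the six Weierstrass points are mapped to points of order dividing two. Since $\theta_2=1/3$, the bound in Theorem \ref{th:main3} is exactly $6$.

Compose the embedding with multiplication by $2$, and call the result $\nu$. Then $m(\nu)=6$, and $N_\nu\simeq K_C$ has degree $2$. So Theorem A is also sharp for $n=2$.

\subsection{Hyperelliptic Jacobians}

Genericity cannot be weakened to simplicity, or to Picard number one. The Jacobian of a very general hyperelliptic curve of genus $n$ has both properties. The construction of section \ref{ss:two} gives a map $\nu$ with $m(\nu)=2n+2$ and $\deg\nu^*\Theta=4n$. This recovers Lazarsfeld's bound \cite{La96}
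$$
\epsilon(\Theta)\leq\frac{2n}{n+1}<2,
$$
whereas the volume bound $(n!)^{1/n}$ tends to infinity.

\subsection{The constants $\theta_n$}\label{ss:num}

The first values are as follows.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccc}
n&2&3&4&5&6&7&8&9&10&11\\ \hline
c_n&0&1&1&2&2&2&3&3&3&3\\
\theta_n&\frac13&\frac13&\frac12&\frac12&\frac35&\frac23&\frac23&\frac57&\frac34&\frac79\\
\lceil\theta_n^{-n}\rceil&9&27&16&32&22&18&26&21&18&16
\end{array}
$$
For $n\geq12$ we have $c_n\geq4$, and so $n\geq\frac12c_n(c_n+1)+2\geq\frac{12}5(c_n+1)$. Hence $\rho_n\geq7n/12$, and
$$
\theta_n^{-n}=\left(1+\frac2{\rho_n}\right)^n\leq e^{2n/\rho_n}\leq e^{24/7}<32 .
$$
Thus $\theta_n^n\geq1/32$ for all $n\geq2$. Finally $\rho_n/n\to1$, so $\theta_n^n\to e^{-2}$.

\begin{thebibliography}{Dem93}

\bibitem[Al]{Al} N. Alvarado, \emph{Seshadri constants and the degree of curves in abelian varieties}, arXiv:2606.09418.

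\bibitem[ACZ]{ACZ} Y. Andr\'e, P. Corvaja and U. Zannier, \emph{The Betti map associated to a section of an abelian scheme}, with an appendix by Z. Gao, Invent. Math. 222 (2020).

\bibitem[Au]{Au} P. Autissier, \emph{Vari\'et\'es ab\'eliennes et th\'eor\`eme de Minkowski--Hlawka}, Manuscripta Math. 149 (2016).

\bibitem[Ba98]{Ba98} T. Bauer, \emph{Seshadri constants and periods of polarized abelian varieties}, Math. Ann. 312 (1998).

\bibitem[Ba99]{Ba99} T. Bauer, \emph{Seshadri constants on algebraic surfaces}, Math. Ann. 313 (1999).

\bibitem[BSz]{BSz} T. Bauer and T. Szemberg, \emph{Local positivity of principally polarized abelian threefolds}, J. Reine Angew. Math. 531 (2001).

\bibitem[Bl]{Bl} H. F. Blichfeldt, \emph{The minimum value of quadratic forms, and the closest packing of spheres}, Math. Ann. 101 (1929).

\bibitem[BS]{BS} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. 117 (1994).

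\bibitem[Deb]{Deb} O. Debarre, \emph{Seshadri constants of abelian varieties}, in: The Fano Conference, Univ. Torino, 2004.

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Singular Hermitian metrics on positive line bundles}, Lecture Notes in Math. 1507, Springer, 1992.

\bibitem[Dem93]{Dem93} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).

\bibitem[DP]{DP} J.-P. Demailly and M. P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[EL]{EL} L. Ein and R. Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque 218 (1993).

\bibitem[Gao17]{Gao17} Z. Gao, \emph{A special point problem of Andr\'e--Pink--Zannier in the universal family of abelian varieties}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).

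\bibitem[Gao20]{Gao20} Z. Gao, \emph{Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compos. Math. 156 (2020).

\bibitem[GH]{GH} P. Griffiths and J. Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem[La96]{La96} R. Lazarsfeld, \emph{Lengths of periods and Seshadri constants of abelian varieties}, Math. Res. Lett. 3 (1996).

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem[LW]{LW} F. Luef and X. Wang, \emph{Gaussian Gabor frames, Seshadri constants and generalized Buser--Sarnak invariants}, Geom. Funct. Anal. 33 (2023).

\bibitem[MP]{MP} D. McDuff and L. Polterovich, \emph{Symplectic packings and algebraic geometry}, Invent. Math. 115 (1994).

\bibitem[Mo]{Mo} B. Moonen, \emph{Linearity properties of Shimura varieties, I}, J. Algebraic Geom. 7 (1998).

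\bibitem[Na]{Na} M. Nakamaye, \emph{Seshadri constants on abelian varieties}, Amer. J. Math. 118 (1996).

\bibitem[NOB]{NOB} \emph{Nagata's conjecture and multipoint Seshadri constants via Newton--Okounkov bodies}, preprint, arXiv:2612.12634.

\bibitem[OAI]{OAI} OpenAI, \emph{Maximal Seshadri constants on arbitrary polarized surfaces}, preprint, 2026, github.com/openai/math.

\bibitem[Pi]{Pi} G. P. Pirola, \emph{Abel--Jacobi invariant and curves on generic abelian varieties}, in: Abelian Varieties (Egloffstein, 1993), de Gruyter, 1995.

\bibitem[St]{St} A. Steffens, \emph{Remarks on Seshadri constants}, Math. Z. 227 (1998).

\bibitem[To]{To} V. Tosatti, \emph{Nakamaye's theorem on complex manifolds}, Proc. Sympos. Pure Math. 97.1, Amer. Math. Soc., 2018.

\end{thebibliography}

\end{document}
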